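\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\ADE}{\mathrm{ADE}}
\newcommand{\CR}{\mathrm{CR}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Gromov-Witten Theory and the Twisted Drinfeld-Sokolov Hierarchies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

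\begin{abstract}
For every twisted affine Kac-Moody algebra we find an enumerative theory whose total descendent potential is a tau function of the associated Drinfeld-Sokolov hierarchy. This solves a problem left open by Liu, Ruan and Zhang. The theories are the Gromov-Witten theories of explicit toric orbifold surfaces, coupled to Witten's $3$-spin class in the case of $D_4^{(3)}$. In particular, the Sawada-Kotera hierarchy governs the Gromov-Witten theory of $[\C^2/\mu_3]$ with weights $(1,1)$.
\end{abstract}

\tableofcontents

\section{Introduction}
The Witten-Kontsevich theorem \cite{Kon,Wit} says that the intersection numbers of $\psi$-classes on $\Mb_{g,n}$ form a tau function of the KdV hierarchy. This hierarchy is the first member of a family constructed by Drinfeld and Sokolov \cite{DS}, who attached an integrable hierarchy to each affine Kac-Moody algebra with a marked vertex. Throughout this paper the marked vertex is the zeroth one. One would like to know which enumerative theories are governed by the other members of the family.

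For the untwisted algebras the answer is known. The hierarchies of ADE type govern the FJRW theories of simple singularities \cite{FSZ,FJR,FGM,GM}. Liu, Ruan and Zhang \cite{LRZ} proved that those of BCFG type govern the invariant sectors of these theories under finite groups of symmetries. In the introduction of that paper they left the twisted algebras
\[
A_{2n}^{(2)},\quad A_{2n-1}^{(2)},\quad D_{n+1}^{(2)},\quad E_6^{(2)},\quad D_4^{(3)}
\]
as an open problem. The same question was raised by Wu \cite{Wu}.

Since then the twisted hierarchies themselves have become well understood. Their tau functions were studied in \cite{DVY,VY,Wu}, and Liu, Wu, Zhang and Zhou \cite{LWZZ} obtained them from untwisted hierarchies by folding affine Dynkin diagrams. The automorphisms needed for this move the zeroth vertex, so the argument of \cite{LRZ} does not carry over. On the geometric side, hierarchies of BKP type have appeared in the spin Gromov-Witten theory of $\mathbb{P}^1$ \cite{GKLS}, in the geometry of residueless differentials \cite{KV}, and in orbifold Saito theory \cite{Bas}. To our knowledge, none of the twisted Drinfeld-Sokolov hierarchies has been matched with an enumerative theory.

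In this paper we do so for all of them. We write $[\C^2/\mu_r](a,b)$ for the quotient stack in which $\zeta\in\mu_r$ acts by $(\zeta^a,\zeta^b)$, and we consider the targets in Table~\ref{tab:main}.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{lll}
\hline
Type & Target & $h$\\
\hline
$A_{2n}^{(2)}$, $n\geq1$ & $[\C^2/\mu_{2n+1}](1,n)$ & $4n+2$\\
$A_{2n-1}^{(2)}$, $n\geq3$ & the total space of $\mathcal{O}(-n)\to\mathbb{P}(1,2n-1)$ & $4n-2$\\
$D_{n+1}^{(2)}$, $n\geq2$ & $[\C^2/\mu_{2n+2}](n+1,1)$ & $2n+2$\\
$E_6^{(2)}$ & $[\C^2/\mu_9](3,2)$ & $18$\\
$D_4^{(3)}$ & $[\C^2/\mu_4](2,1)$, coupled to the $3$-spin class & $12$\\
\hline
\end{tabular}
\caption{The targets.}
\label{tab:main}
\end{table}

The targets are not compact. We only insert \textit{narrow} classes, which are the linear combinations of compact divisors and of twisted sectors supported at a point. The Gromov-Witten classes are then defined without equivariant parameters. For a target $[\C^2/\mu_r](a,b)$ they are the push-forwards of the Hurwitz-Hodge classes
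\begin{equation}
c_{\mathrm{top}}(R^1\pi_*\mathcal{L}^a)\,c_{\mathrm{top}}(R^1\pi_*\mathcal{L}^b)
\label{eq:hh}
\end{equation}
from $\Mb_{g,n}(B\mu_r)$ to $\Mb_{g,n}$, where $\mathcal{L}$ is the universal $r$-torsion line bundle. In the last row we take the tensor product of these classes with Witten's $3$-spin class. In the second row the Novikov variable is given an arbitrary complex value.

In each case the phase space has a homogeneous basis $\{\phi_m\}$ indexed by the exponents $0<m<h$ of the twisted algebra. The degree of $\phi_m$ is $\frac{m}{h}+\frac12$ in the first four rows and $\frac{m}{12}+\frac23$ in the last one. Let
\begin{equation}
\F=\sum_{g\geq0,\,n\geq1}\frac{\varepsilon^{2g}}{n!}\sum_{m_i,p_i}\langle\tau_{p_1}(\phi_{m_1})\cdots\tau_{p_n}(\phi_{m_n})\rangle_g\,t^{m_1,p_1}\cdots t^{m_n,p_n}
\label{eq:potential}
\end{equation}
be the generating series of the descendent invariants. Our main result is the following theorem.

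\begin{thm}
\label{thm:main}
For each row of Table~\ref{tab:main} there are nonzero constants $c_{m,p}$ such that $\exp(\varepsilon^{-2}\F)$, as a function of the variables
\[
T_{m+ph}=\varepsilon^{-1}c_{m,p}\,t^{m,p},
\]
is a tau function of the Drinfeld-Sokolov hierarchy of the indicated twisted type.
\end{thm}

Thus the descendent variables correspond bijectively to the flows of the hierarchy. Unlike FJRW theories, these theories have no flat identity. The spatial variable $t^{1,0}$ belongs to the twisted sector of smallest age, and the solution is not selected by a string equation. It is selected by finitely many genus zero primary invariants, which together with the hierarchy determine all the invariants with at least two insertions (Corollary~\ref{cor:initial}).

The proof has three steps. First, we characterize the fixed locus of the folding: a tau function of the ambient simply laced hierarchy is a twisted tau function as soon as it is independent of certain times. Second, we embed the target in a larger toric surface with one or two compact divisors. Its narrow Gromov-Witten classes form a semisimple cohomological field theory (CohFT) with the same $R$-matrix as a simple singularity, and so they give a tau function of the ambient hierarchy. Third, we set the Novikov variables of the added divisors to zero. The potential then becomes linear in exactly the times singled out in the first step.

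Section~\ref{sec:ds} treats the hierarchies and contains the first step. Section~\ref{sec:cohft} gives a criterion for a CohFT without identity to solve a simply laced hierarchy. Section~\ref{sec:gw} deals with the surfaces and completes the proof of Theorem~\ref{thm:main}. Examples are given in Section~\ref{sec:examples}.

\section{Drinfeld-Sokolov hierarchies with $\Gamma$-action}
\label{sec:ds}
We refer to \cite{Kac}, Chapter 14, for the facts on affine Lie algebras used below.

\subsection{Tau functions}
Let $\g$ be the derived algebra of a simply laced or twisted affine Kac-Moody algebra, with Chevalley generators $e_i,f_i$, $0\leq i\leq\ell(\g)$, and center $\C K$. We use the principal gradation $\g=\bigoplus\g_j$, in which $\deg e_i=-\deg f_i=1$. Put $L=\g/\C K$ and $\Lambda=\sum e_i$, and let $\s=\bigoplus_{j\neq0}\s_j$ be the centralizer of $\Lambda$ in $L$. We regard $\s_j$ as a subspace of $\g_j$. The integers $j$, counted with multiplicities $\dim\s_j$, are the exponents of $\g$. With respect to the invariant bilinear form there is an orthogonal decomposition $L=\s\oplus\mathrm{Im}\,\ad_\Lambda$, and $\ad_\Lambda$ is bijective on the second summand. Hence
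\begin{equation}
\dim\g_j=\ell(\g)+\dim\s_j,\quad j\neq0.
\label{eq:dim}
\end{equation}

Choose a homogeneous basis $\{\Lambda_a\}$ of $\s_{>0}$ with $\Lambda_1=\Lambda$. Let $T_a$ be the dual coordinates, and put $\deg T_a=m_a:=\deg\Lambda_a$. Denote by $v_0$ the highest weight vector of the basic representation, and by $\langle v_0,-\rangle$ the coefficient of $v_0$. The map $v\mapsto\langle v_0,\exp(\sum T_a\Lambda_a)v\rangle$ is an isomorphism from this representation onto $\C[T]$. For each element $\gamma$ of the group $N(\g)=\exp\prod_{j<0}\g_j$, the series
\begin{equation}
\tau_\gamma(T)=\Bigl\langle v_0,\exp\Bigl(\sum T_a\Lambda_a\Bigr)\gamma v_0\Bigr\rangle
\label{eq:tau}
\end{equation}
is a tau function of the Drinfeld-Sokolov hierarchy of $\g$ \cite{HM,Wu}.

From now on $\g$ is simply laced, with Coxeter number $h$. Then $L$ is the loop algebra of a simple Lie algebra in a variable $\lambda$ of degree $h$. Put
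\[
V=\bigoplus_{0<j<h}\s_j,\quad\text{so that}\quad\s_{>0}=V[\lambda].
\]
The invariant form of the simple Lie algebra, evaluated at $\lambda=1$, is nondegenerate on $V$. For $\phi\in V$ let $w_\phi=\partial_{T_1}\partial_\phi\log\tau$, where $\partial_\phi$ is the derivative in the direction $\phi$. These are the normal coordinates of the hierarchy. Its tau functions are the solutions of a system
\begin{equation}
\frac{\partial^2\log\tau}{\partial T_a\partial T_b}=\Omega_{a,b}(w,\partial_{T_1}w,\partial^2_{T_1}w,\ldots).
\label{eq:omega}
\end{equation}
Here $\Omega_{a,b}$ is a homogeneous polynomial of degree $m_a+m_b$, where $\deg\partial_{T_1}^jw_\phi=m+1+j$ for $\phi\in\s_m$ (see \cite{BDY,LRZ,Wu}).

\subsection{Folding of affine Lie algebras}
The center of the simply connected group associated with $\g$ acts on the affine Dynkin diagram, and hence on $\g$ by permuting the Chevalley generators. Let $\Gamma$ be one of its subgroups listed in Table~\ref{tab:fold}. In the second row $\Gamma$ is either of the two subgroups that move the zeroth vertex to a spinor vertex. In the third row it moves the zeroth vertex to the vector vertex.

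The sums of the $e_i$ and of the $f_i$ over the $\Gamma$-orbits generate a twisted affine Lie algebra $\bar\g\subset\g$ of the type shown in the table (\cite{LWZZ}, Theorem 1.2, applied twice for the first row). Its zeroth vertex is the orbit of the zeroth vertex of $\g$. The other vertices generate a simple Lie algebra $\fa$ of rank $\ell=\ell(\bar\g)$. We denote the set of exponents of $\fa$ by $I$.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{llllll}
\hline
$\bar\g$ & $\g$ & $\Gamma$ & $\fa$ & $I$ & Exponents of $V'$\\
\hline
$A_{2n}^{(2)}$ & $D_{2n+2}^{(1)}$ & $\Z_2\times\Z_2$ & $C_n$ & $1,3,\ldots,2n-1$ & $2n+1,\ 2n+1$\\
$A_{2n-1}^{(2)}$ & $D_{2n}^{(1)}$ & $\Z_2$ & $C_n$ & $1,3,\ldots,2n-1$ & $2n-1$\\
$D_{n+1}^{(2)}$ & $D_{n+2}^{(1)}$ & $\Z_2$ & $B_n$ & $1,3,\ldots,2n-1$ & $n+1$\\
$E_6^{(2)}$ & $E_7^{(1)}$ & $\Z_2$ & $F_4$ & $1,5,7,11$ & $9$\\
$D_4^{(3)}$ & $E_6^{(1)}$ & $\Z_3$ & $G_2$ & $1,5$ & $4,\ 8$\\
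\hline
\end{tabular}
\caption{The foldings.}
\label{tab:fold}
\end{table}

The algebras $\g$ and $\bar\g$ have the same element $\Lambda$. Put $\bar L=\bar\g/\C K$ and $\bar\s=\s\cap\bar L$. Let $\s'$ be the orthogonal complement of $\bar\s$ in $\s$. The next lemma is a variant of the description of the $\Gamma$-invariant subalgebra in \cite{LWZZ}.

\begin{lem}
\label{lem:fold}
We have $\s=\bar\s\oplus\s'$, and both summands are stable under multiplication by $\lambda^{\pm1}$. The subspaces $\s'_j\subset\g$ commute with $\bar\g$.
\end{lem}

\begin{proof}
An element of $\Gamma$ acts on $L$ as an inner automorphism defined over $\C[\lambda^{\pm1}]$, composed with a substitution $\lambda\mapsto c\lambda$. It fixes $\Lambda$, and the basic invariant polynomial of degree $h$ takes a nonzero multiple of $\lambda$ as its value at $\Lambda$. So $c=1$. Since $\Lambda$ is regular semisimple, its centralizer in the adjoint group is a torus. Therefore $\Gamma$ acts trivially on $\s$.

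The graded pieces of $(\mathrm{Im}\,\ad_\Lambda)^\Gamma$ are identified with each other by $\ad_\Lambda$, and the piece of degree zero has dimension $\ell$. By \eqref{eq:dim} for $\bar\g$, this space equals $[\Lambda,\bar L]$. The invariant form is nondegenerate on $\bar L$, so we obtain orthogonal decompositions
\[
\s=\bar\s\oplus\s',\qquad L^\Gamma=\bar L\oplus\s'.
\]
In particular $\s'$ is an $\bar L$-module. Its annihilator is an ideal containing $\Lambda$. This ideal contains $\bar L_1=\C\Lambda+[\bar L_0,\Lambda]$, and so it is all of $\bar L$. Hence $\s'$ is the center of $L^\Gamma$. It follows that $\s'$ and its orthogonal complement $\bar\s$ are stable under $\lambda^{\pm1}$.

Finally, let $Y\in\s'_j$ and $Z\in\bar\g_{-j}$. Their bracket in $\g$ is a multiple of $K$. Its pairing with the principal derivation is $j(Y|Z)=0$, so it vanishes.
\end{proof}

We obtain an orthogonal decomposition $V=\bar V\oplus V'$ with $\bar\s_{>0}=\bar V[\lambda]$ and $\s'_{>0}=V'[\lambda]$. The last column of Table~\ref{tab:fold} follows by comparing the exponents of $\g$ and $\bar\g$. We choose the basis $\{\Lambda_a\}$ compatibly with this decomposition, and call the coordinates on $V'[\lambda]$ the \textit{extra times}. The exponents of $\bar\g$ have multiplicity one, so we denote the remaining times by $T_j$, where $j$ is a positive exponent of $\bar\g$.

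The vector $v_0$ generates the basic representation of $\bar\g$. If $\gamma\in N(\bar\g)$, then the elements of $\s'_{>0}$ commute with $\gamma$ and annihilate $v_0$. Therefore the tau function $\tau_\gamma$ of $\g$ does not depend on the extra times, and it is the tau function \eqref{eq:tau} of $\bar\g$. We prove the converse in Section~\ref{subsec:char}.

\subsection{Simple singularities}
Let $f_0$ be a quasi-homogeneous polynomial of weight one that defines a simple singularity of the same type as $\g$. Let $A$ be its Milnor ring, and let $\eta$ be a nonzero multiple of the residue pairing. We say that an element of $A$ of weight $\frac{m-1}{h}$ has exponent $m$. The base of the miniversal deformation of $f_0$ is a Frobenius manifold, whose flat vector fields are identified with $A$ \cite{Her,Sai}. We need the following form of the generalized Witten conjecture.

\begin{thm}[\cite{FSZ,FJR,FGM,GM}; see also \cite{BDY,LRZ}]
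\label{thm:ade}
There is a homogeneous CohFT with flat identity on $(A,\eta)$ whose Frobenius manifold is that of $f_0$, and whose generating series $\F^\ADE$ has the following property. There are nonzero constants $c_{m,p}$ and an isomorphism $A\cong V$ such that $\exp(\varepsilon^{-2}\F^\ADE)$ satisfies \eqref{eq:omega} after the substitution
\begin{equation}
\sum_aT_a\Lambda_a=\varepsilon^{-1}\sum_{\alpha,p}c_{m_\alpha,p}\,t^{\alpha,p}\lambda^p\phi_\alpha.
\label{eq:times}
\end{equation}
Here $\{\phi_\alpha\}$ is a homogeneous basis of $A$ with exponents $m_\alpha$. The isomorphism preserves exponents, and it preserves the bilinear forms up to a factor.
\end{thm}

The normalization of $\eta$ is immaterial, since changing it amounts to rescaling $\varepsilon$.

\begin{defn}
A series $\G\in\C[[\varepsilon,t^{\alpha,p}]]$ solves the hierarchy of $\g$ if $\log\tau=\varepsilon^{-2}\G$ satisfies \eqref{eq:omega} after the substitution \eqref{eq:times}.
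\end{defn}

This is a system of autonomous differential equations, polynomial in $\varepsilon$ and in the derivatives of $\G$ of order at least two. In particular it is insensitive to adding an affine function of the times.

We identify $V$ with $A$. Let $\phi,\phi'\in A$ be homogeneous. By Theorem~\ref{thm:ade}, the part of $\Omega_{\phi,\phi'}$ without derivatives is, up to the factors in \eqref{eq:times}, the second derivative of the Frobenius potential along $\phi$ and $\phi'$. The cubic part of this potential is given by the multiplication in $A$. By homogeneity we get
\begin{equation}
\Omega_{\phi,\phi'}=c\,w_{\phi\phi'}+(\text{a differential polynomial in normal coordinates of lower degree}),\quad c\neq0.
\label{eq:linear}
\end{equation}

We choose $f_0$ and a subspace $A'\subset A$ as in Table~\ref{tab:sing}. The last column gives the quotient of $A$ by the ideal generated by $A'$. In each row, the exponents of this quotient are exactly the elements of $I$.

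\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{llll}
\hline
$\bar\g$ & $f_0$ & Basis of $A'$ & $A/(A')$\\
\hline
$A_{2n}^{(2)}$ & $x_1^{n+1}x_2+x_1x_2^2$ & $x_1^n,\ x_2$ & $\C[x_1]/(x_1^n)$\\
$A_{2n-1}^{(2)}$ & $x_1^{n}x_2+x_1x_2^2$ & $nx_1^{n-1}+x_2$ & $\C[x_1]/(x_1^n)$\\
$D_{n+1}^{(2)}$ & $x_1^2x_2+x_2^{n+1}$ & $x_1$ & $\C[x_2]/(x_2^n)$\\
$E_6^{(2)}$ & $x_1^3x_2+x_2^3$ & $x_1^2$ & $\C[x_1,x_2]/(x_1^2,x_2^2)$\\
$D_4^{(3)}$ & $x_1^2x_2+x_2^2+x_3^3$ & $x_1,\ x_1x_3$ & $\C[x_3]/(x_3^2)$\\
\hline
\end{tabular}
\caption{The singularities.}
\label{tab:sing}
\end{table}

\begin{lem}
\label{lem:position}
After conjugating $\Gamma$ by a diagram automorphism that fixes the zeroth vertex, we have $V'=A'$.
\end{lem}

\begin{proof}
The two subspaces are graded and have the same exponents. This proves the lemma unless $\g=D_{2k}^{(1)}$ and both are lines in the plane $P=\s_{2k-1}$. Assume that we are in this case.

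Let $\delta$ be a diagram involution fixing the zeroth vertex. It is unique if $k\geq3$. It acts on $V$ as a reflection, with $(-1)$-eigenline $P_\delta\subset P$. It is a symmetry of \eqref{eq:omega}, and hence of the Frobenius potential (cf.\ \cite{LRZ}).

We first locate $V'$. Evaluation at $\lambda=1$ identifies $V$ with a Cartan subalgebra of $\mathfrak{so}_{4k}$, and $P$ with the $(-1)$-eigenspace of a Coxeter element \cite{Kos}. We can choose orthonormal coordinates $\epsilon_i$ in which the roots are $\pm\epsilon_i\pm\epsilon_j$, the involution $\delta$ changes the sign of $\epsilon_{2k}$, and
\[
P=\{(a,\ldots,a,b)\mid a,b\in\C\}.
\]
The evaluation of $L^\Gamma=\bar L\oplus\s'$ is a reductive subalgebra of rank $2k$ with center $V'$. Its derived algebra is a quotient of $\bar L$ of rank $2k-1$. So it has type $D_{2k-1}$ if $\bar\g=D_{2k-1}^{(2)}$, and type $A_{2k-1}$ if $\bar\g=A_{2k-1}^{(2)}$.

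Only three lines in $P$ are orthogonal to a root subsystem of rank $2k-1$. One is $P_\delta=\{a=0\}$, where the subsystem is $D_{2k-1}$. The others are $\{b=\pm a\}$, where it is $A_{2k-1}$. If $\Gamma$ is the vector subgroup, then it commutes with $\delta$. Hence $V'$ is $\delta$-stable, and so $V'=P_\delta$. For $k\geq3$ the system $A_{2k-1}$ is not contained in $D_{2k-1}$. So the two spinor subgroups, which are exchanged by $\delta$, give the two lines $\{b=\pm a\}$. These are precisely the lines $\C\xi\subset P$ satisfying
\begin{equation}
\frac{\eta(\xi,\pi)^2}{\eta(\xi,\xi)\,\eta(\pi,\pi)}=\frac1{2k},\quad 0\neq\pi\in P_\delta.
\label{eq:angle}
\end{equation}

Suppose that $k\geq3$. The product of $P_\delta$ with the element of exponent $3$ is anti-invariant under $\delta$ and has exponent $2k+1$, so it vanishes. For $f_0=x_1^2x_2+x_2^{2k-1}$ this forces $P_\delta=\C x_1=A'$. For $f_0=x_1^kx_2+x_1x_2^2$ it forces $P_\delta=\C(x_1^{k-1}+2x_2)$. In this ring we have
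\begin{equation}
x_1^{2k-2}=-2x_1^{k-1}x_2,\qquad x_2^2=-kx_1^{k-1}x_2,
\label{eq:looprel}
\end{equation}
and these relations show that $\xi=kx_1^{k-1}+x_2$ satisfies \eqref{eq:angle}.

It remains to consider $k=2$ and $f_0=x_1^2x_2+x_2^3$. The Frobenius potential of $D_4$ contains the product of a nonzero cubic form on $P$ with the coordinate of exponent $5$. If the reflection in a line of $P$ preserves the potential, then the cubic form vanishes on this line. Its three zeros are therefore the lines $P_\delta$ of the three diagram involutions. The symmetry $x_1\mapsto-x_1$ of $f_0$ is the reflection in $A'$, so $A'=P_\delta$ for some $\delta$. We take for $\Gamma$ the corresponding vector subgroup.
\end{proof}

We fix $\Gamma$ as in Lemma~\ref{lem:position} for the rest of the paper.

\subsection{A characterization of the twisted tau functions}
\label{subsec:char}
For $m\in I$ we write $w_m=\partial_{T_1}\partial_{T_m}\log\tau$.

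\begin{thm}
\label{thm:char}
Let $\tau\in\C[[T]]$ be a solution of \eqref{eq:omega} with $\tau(0)=1$ that does not depend on the extra times. Then $\tau=\tau_\gamma$ for some $\gamma\in N(\bar\g)$. In particular, $\tau$ is a tau function of the Drinfeld-Sokolov hierarchy of $\bar\g$. Moreover, $\log\tau$ is determined up to linear terms by the restrictions of the functions $w_m$, $m\in I$, to the $T_1$-axis.
\end{thm}

\begin{proof}
Let $\mathcal{T}$ be the set of all series $\tau$ satisfying the assumptions. It contains $\tau_\gamma$ for every $\gamma\in N(\bar\g)$.

For $\tau\in\mathcal{T}$ we have $\Omega_{\xi,\phi}=0$ for all $\xi\in V'=A'$ and $\phi\in A$. By \eqref{eq:linear}, these equations express each $w_\zeta$, with $\zeta$ a homogeneous element of the ideal $(A')$, through normal coordinates of lower degree. The lines $\bar\s_m$, $m\in I$, span a complement of this ideal. By induction on the degree, all normal coordinates are homogeneous differential polynomials in the $w_m$, $m\in I$, and these polynomials do not depend on $\tau\in\mathcal{T}$. By \eqref{eq:omega}, the same holds for all derivatives of $\log\tau$ of order at least two. This proves the last assertion.

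Let us call the following monomials \textit{free}:
\[
T_j\quad(j>0\text{ an exponent of }\bar\g),\qquad T_1^aT_m\quad(m\in I,\ a\geq1).
\]
Taking homogeneity into account, we have shown:
\begin{itemize}
\item[$(*)$] For $\tau\in\mathcal{T}$, the part of $\log\tau$ of degree $\leq k$ is determined by the coefficients of the free monomials of degree $\leq k$.
\end{itemize}
The number of free monomials of degree $k$ is $\nu_k=\dim\bar\s_k+\#\{m\in I\mid m<k\}$.

For $Y\in\bar\g_{-k}$ put $P_Y=\langle v_0,\exp(\sum T_a\Lambda_a)Yv_0\rangle$. This polynomial is homogeneous of degree $k$, and
\begin{equation}
\log\tau_{\gamma\exp Y}=\log\tau_\gamma+P_Y+(\text{terms of degree}>k),\quad\gamma\in N(\bar\g).
\label{eq:step}
\end{equation}
Let $\Phi_k\colon\bar\g_{-k}\to\C^{\nu_k}$ send $Y$ to the coefficients of the free monomials in $P_Y$.

Suppose that $\Phi_k(Y)=0$. Applying $(*)$ to $\tau_{\exp Y}$ and to the tau function $1$, we get $P_Y=0$, that is, $Yv_0=0$. A nonzero negative root vector annihilates $v_0$ only if its root is orthogonal to the highest weight. So $Y\in\fa_{-k}$. By \cite{Kos} we have $\dim\fa_{-k}=\#\{m\in I\mid m\geq k\}$. Together with \eqref{eq:dim} this gives
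\[
\mathrm{rank}\,\Phi_k\geq\ell+\dim\bar\s_k-\#\{m\in I\mid m\geq k\}=\nu_k.
\]
Thus $\Phi_k$ is surjective.

Now let $\tau\in\mathcal{T}$. By \eqref{eq:step} we can choose $Y_k\in\bar\g_{-k}$ successively so that, for $\gamma=\exp Y_1\exp Y_2\cdots$, all the free monomials have the same coefficients in $\log\tau_\gamma$ and in $\log\tau$. Then $\tau=\tau_\gamma$ by $(*)$.
\end{proof}

\section{CohFT without identity and integrable hierarchies}
\label{sec:cohft}
\subsection{Semisimple cohomological field theories}
Let $H$ be a finite dimensional vector space with a nondegenerate symmetric bilinear form $\eta$. By a CohFT we mean a collection of $\mathfrak{S}_n$-equivariant maps $C_{g,n}\colon H^{\otimes n}\to H^*(\Mb_{g,n},\C)$ satisfying the gluing axioms for separating and nonseparating nodes. No identity is required. Its ancestor potential $\F^C$ is defined as in \eqref{eq:potential}, with the sum over the stable range. We regard it as a formal function of $t(z)=\sum t^{\alpha,p}\phi_\alpha z^p$.

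The map $C_{0,3}$ defines a product $*$ on $H$. We call $C$ semisimple if this algebra is a direct sum of copies of $\C$. We call $C$ homogeneous of charge $d$ if there are a gradation $|\cdot|$ on $H$, for which $\eta$ has degree $d$, and a vector $\rho\in H$ such that
\begin{equation}
\pi_*C_{g,n+1}(\phi_1,\ldots,\phi_n,\rho)=\Bigl(d(g-1)+\sum_i|\phi_i|-\deg\Bigr)C_{g,n}(\phi_1,\ldots,\phi_n)
\label{eq:hom}
\end{equation}
for all homogeneous $\phi_i$. Here $\pi$ forgets the last marked point and $\deg$ is the complex cohomological degree. In this case we put $\mu=|\cdot|-\frac d2$ and $U=\rho\,*$.

Fix an orthonormal basis $\{\mathbf{e}_i\}$ of $H$. For a series $y(z)=\sum_iy_i(z)\mathbf{e}_i\in H[[z]]$ with all $y_i(0)\neq0$, define a CohFT $K^y$ by
\[
K^y_{g,n}(\mathbf{e}_i,\ldots,\mathbf{e}_i)=y_i(0)^{2-2g-n}\exp\Bigl(\sum_{j\geq1}\sigma_{i,j}\kappa_j\Bigr),\qquad\sum_{j\geq1}\sigma_{i,j}z^j=-\log\frac{y_i(z)}{y_i(0)},
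\]
and by letting it vanish on the other tuples of basis vectors. A series $R(z)=1+R_1z+\cdots$ with $R^*(-z)R(z)=1$ acts on CohFTs by Givental's sum over stable graphs. We follow the conventions of \cite{PPZ}.

\begin{thm}[\cite{Tel}; see also \cite{CGG}, Section 3]
\label{thm:teleman}
Let $C$ be a semisimple CohFT, and let $\{\mathbf{e}_i\}$ be its normalized idempotents. Then there are $R$ and $y$ such that $C_{g,n}=(R.K^y)_{g,n}$ for $n\geq1$. If $C$ is homogeneous, then
\begin{equation}
[R_{j+1},U]=(j+\mu)R_j,\quad j\geq0.
\label{eq:R}
\end{equation}
\end{thm}

If $U$ has distinct eigenvalues, then the $\mathbf{e}_i$ are its eigenvectors and \eqref{eq:R} determines $R$.

We use two standard properties of these theories. The first is that $R$ conjugates translations to translations \cite{PPZ}. If $t'\in zH[z]$ has formal variables as its coefficients, then
\begin{equation}
\F^{R.K^y}(t+t')=\F^{R.K^{y'}}(t)+\mathrm{const},\qquad y'=y-z^{-1}R^{-1}t'.
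\label{eq:translation}
\end{equation}
The second is that the $R$-matrix of a tensor product of semisimple CohFTs is the tensor product of their $R$-matrices. Indeed, the restriction of $(R.K^y)_{g,n}(\phi_1,\ldots,\phi_n)$ to $\mathcal{M}_{g,n}$ is
\[
\sum_iK^y_{g,n}(\mathbf{e}_i,\ldots,\mathbf{e}_i)\prod_{j=1}^n\eta\bigl(R^{-1}(\psi_j)\phi_j,\mathbf{e}_i\bigr).
\]
This expression is multiplicative under tensor products. It determines $R$, because the $\kappa$- and $\psi$-classes are algebraically independent in the stable cohomology.

\subsection{A criterion for solving a simply laced hierarchy}
Suppose that the eigenvalues of $\mu$ lie in $(-\frac12,\frac12)$. Then there is a unique series $S=1+S_1z^{-1}+\cdots$ such that
\begin{equation}
jS_j+[S_j,\mu]=US_{j-1},\quad j\geq1.
\label{eq:S}
\end{equation}
Its coefficients depend polynomially on $U$. For a CohFT $C$ on $H$ and $t=\sum t_pz^p$, we set
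\begin{equation}
\G^C(t)=\frac12\sum_{p,p'}\eta(t_p,W_{p,p'}t_{p'})+\F^C\bigl([St]_+\bigr),\qquad\sum_{p,p'}\frac{W_{p,p'}}{z_1^{p}z_2^{p'}}=\frac{S^*(z_1)S(z_2)-1}{z_1^{-1}+z_2^{-1}},
\label{eq:G}
\end{equation}
where $[\,\cdot\,]_+$ is the polynomial part in $z$. This is the formula of Kontsevich-Manin and Givental \cite{Giv1,KM} that expresses descendents through ancestors, up to an affine function of $t$.

Now let $H=A$ be the Milnor ring of a simple singularity, and let $\mu$ act on the elements of exponent $m$ by $\frac mh-\frac12$. For a point $v$ of the Frobenius manifold, denote by $U_v$ the multiplication by the Euler vector field. Its eigenvalues are the critical values of the corresponding deformation of $f_0$.

The next proposition says that the property of solving the hierarchy does not depend on $y$. The idea that only the $R$-matrix matters goes back to Givental \cite{Giv2}. It also underlies the relation between the negative spin classes and the Gelfand-Dickey hierarchies in \cite{CGG}.

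\begin{prop}
\label{prop:criterion}
Suppose that $U=U_v$ has distinct eigenvalues. Let $\{\mathbf{e}_i\}$ be an orthonormal eigenbasis, and let $R$ and $S$ be given by \eqref{eq:R} and \eqref{eq:S}. Then $\G^{R.K^y}$ solves the hierarchy of $\g$ for every $y$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:teleman}, the CohFT of Theorem~\ref{thm:ade}, shifted to the point $v$, has the form $R.K^{y^0}$ for some $y^0$. By \cite{Giv1,KM}, the series $\G^{R.K^{y^0}}(t)$ and $\F^\ADE(v+t)$ differ by an affine function of $t$. The equations are autonomous, so the assertion holds for $y=y^0$.

The map $t\mapsto[St]_+$ is a linear automorphism of $H[z]$. So, by \eqref{eq:translation}, a formal shift of the times changes any finite set of coefficients of $y^0$ by independent formal variables, and the result is still a solution.

Now substitute $\G^{R.K^y}$ into one of the equations, and take the coefficient of a monomial in $\varepsilon$ and the $t^{\alpha,p}$. This coefficient is a polynomial in the $y_i(0)^{-1}$ and in finitely many coefficients of $y$. Its Taylor series at $y^0$ vanishes, so it vanishes identically.
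\end{proof}

\section{Gromov-Witten theory of toric orbifold surfaces}
\label{sec:gw}
We refer to \cite{BCS} for toric stacks and to \cite{AGV} for orbifold Gromov-Witten theory. All degrees are complex degrees, and the $\psi$-classes are those of the coarse curves.

\subsection{The surfaces}
Let $\X$ be the toric orbifold surface whose stacky fan subdivides the first quadrant by one of the following lists of vectors $b_0,b_1,\ldots$. We attach to it a polynomial $f_q$:
\begin{align*}
\text{(loop)}\quad&(1,0),\ (k,1),\ (1,2),\ (0,1),&f_q&=x_1^kx_2+x_1x_2^2+q_1x_1+q_2x_2,\\
\text{(chain)}\quad&(1,0),\ (k,1),\ (0,s),&f_q&=x_1^kx_2+x_2^s+q_1x_1.
\end{align*}
In the loop case $k\geq2$, and we put $s=1$. In the chain case either $k=2$ and $s\geq2$, or $k=s=3$. The polynomial $f_0=\mathbf{x}^{b_1}+\mathbf{x}^{b_2}$ defines a simple singularity of type $D_{2k}$, $D_{s+1}$ (with $D_3=A_3$) or $E_7$ respectively.

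The chart of the cone spanned by $b_1$ and $b_2$ is $[\C^2/\mu_{2k-1}](1,k-1)$ in the loop case and $[\C^2/\mu_{ks}](s,k-1)$ in the chain case. Let $r$ be the order of this group. The other charts are copies of $\C^2$.

Let $D_i$ be the divisor of $b_i$. The compact divisors are $D_1,D_2$ in the loop case and $D_1$ in the chain case. We denote their union by $E$. Their intersection matrices are
\begin{equation}
\frac1{2k-1}\begin{pmatrix}-2&1\\1&-k\end{pmatrix}\qquad\text{and}\qquad\Bigl(-\frac1k\Bigr)
\label{eq:int}
\end{equation}
respectively, and both are negative definite. We take $q_i$ as the Novikov variable of the compact curve $D_i$. Its degree is
\begin{equation}
\deg q_i=c_1(\X)\cdot D_i=1-\wt(x_i)>\tfrac12.
\label{eq:degq}
\end{equation}

The twisted sectors supported at a point correspond to the lattice points $b$ in the interior of the parallelogram spanned by $b_1$ and $b_2$. Let $\varphi_b$ be their fundamental classes. Put $\varphi_{b_i}=D_i$ when $D_i$ is compact, and let $B$ be the set of all the indices obtained in this way. The narrow cohomology (cf.\ \cite{Sho}) is
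\[
H=\bigoplus_{b\in B}\C\varphi_b\subset H^*_\CR(\X).
\]
Its elements have compact support, and the orbifold Poincar\'e pairing $\eta$ is nondegenerate on it. A complement of $H$ is spanned by $1$ and by the fundamental classes $1_j$, $0<j<s$, of the twisted sectors along $D_2$. Note that $\rho=c_1(\X)$ lies in $H$.

\begin{lem}
\label{lem:iso}
The assignment $\mathbf{x}^{b-(1,1)}\mapsto\varphi_b$, $b\in B$, is an isomorphism $A\cong H$. It sends the elements of exponent $m$ to classes of degree $\frac mh+\frac12$. It is an isometry for a suitable normalization of the residue pairing.
\end{lem}

\begin{proof}
In the loop case the monomials are $x_1^ix_2^j$ with $i<k$ and $j<2$. In the chain case they are $x_1^ix_2^j$ with $i<k-1$ and $j<s$, together with $x_1^{k-1}$. These are bases of the Milnor rings. The degree of $\varphi_b$ is $\wt(\mathbf{x}^b)$, and $\wt(x_1x_2)=\frac1h+\frac12$. This gives the second assertion.

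Normalize the residue of $\mathbf{x}^{b_1+b_2-(2,2)}$ to be $\frac1r$. By the diagonal symmetries of $f_0$, the monomials with indices $b,b'$ are orthogonal unless $b+b'\in\Z b_1+\Z b_2$. If one of the indices belongs to a twisted sector, this condition means $b+b'=b_1+b_2$, and then both pairings equal $\frac1r$. For the compact divisors we compare \eqref{eq:int} with \eqref{eq:looprel} in the loop case, and with the relation $x_1^{2k-2}=-sx_1^{k-2}x_2^{s-1}$ in the chain case.
\end{proof}

\subsection{The narrow CohFT}
For $n\geq1$ let $C^q_{g,n}\colon H^{\otimes n}\to H^*(\Mb_{g,n},\C)$ be the Gromov-Witten classes of $\X$, summed over the curve classes $\beta$ with weights $q^\beta$. The term of class $\beta$ has degree
\begin{equation}
2(g-1)+\sum_i|\phi_i|-c_1(\X)\cdot\beta.
\label{eq:degree}
\end{equation}
So, by \eqref{eq:degq}, these classes are polynomials in $q$. Let $\F^q_\X$ be the generating series of the descendent invariants with insertions from $H$.

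\begin{prop}
\label{prop:narrow}
For every value of $q$ the following statements hold.
\begin{enumerate}[label=$\arabic*.$]
\item The classes $C^q_{g,n}$ extend to a homogeneous CohFT on $H$ of charge $2$ with $\rho=c_1(\X)$.
\item The space $H$ is an ideal in the small quantum cohomology of $\X$.
\item The series $\F^q_\X$ and $\G^{C^q}$ differ by an affine function of $t$.
\end{enumerate}
\end{prop}

\begin{proof}
Compactify $\X$ to $\overline\X$ by adding the vectors $(-1,0)$ and $(0,-1)$ to the fan. Contracting $E$ in the coarse space of $\overline\X$ gives the coarse space of $\overline{\mathcal{Y}}=\mathbb{P}^1\times\mathbb{P}(1,s)$, and the two stacks are isomorphic away from $E$ and its image. The contracted curve classes form a face of the effective cone. Hence the Gromov-Witten classes of $\overline\X$, summed over this face only, form a CohFT $\overline C$. A stable map contributing to it either is constant on coarse spaces or has its image in $E$. For $n\geq1$ the restriction of $\overline C_{g,n}$ to $H^{\otimes n}$ is $C^q_{g,n}$.

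We have $H^*_\CR(\overline\X)=H\oplus H^\perp$. The space $H^\perp\cong H^*_\CR(\overline{\mathcal{Y}})$ has the basis
\[
1,\quad1_j,\quad D,\quad D',\quad\pt,\quad\pt_j\qquad(0<j<s),
\]
where $D,D'$ are the divisors at infinity and $\pt_j$ is the point class of the $j$-th twisted sector along $D_2$. Let us call $D,D',\pt,\pt_j$ \textit{distant}, since they can be supported away from $E$. A class $\overline C_{g,n}$ vanishes if it has both an insertion from $H$ and a distant insertion. The inverse of the pairing on $H^\perp$ is a combination of
\[
1\otimes\pt,\qquad1_j\otimes\pt_{s-j},\qquad D\otimes D'
\]
and their transposes. Each of these tensors has a distant factor.

Consider the gluing axioms of $\overline C$ with $n\geq1$ insertions from $H$. At a nonseparating node, and at a separating node with marked points on both sides, all the terms coming from $H^\perp$ vanish. If one side has genus $g'\geq1$ and no marked points, the only remaining terms contain a factor $\overline C_{g',1}(\pt)$ or $\overline C_{g',1}(\pt_j)$. The first equals $\lambda_{g'}^2$, which is zero by Mumford's relation. The second vanishes because a $\mu_s$-cover cannot have nontrivial monodromy at exactly one marked point. Thus the gluing axioms hold on $H$ for $n\geq1$.

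For $n=0$ we define $C^q_{g,0}$ as $\overline C_{g,0}$ minus the degree zero Gromov-Witten class of $\overline{\mathcal{Y}}$. By the same argument, the nonzero boundary terms coming from $H^\perp$ involve only constant maps away from $E$, so they cancel in this difference. The homogeneity \eqref{eq:hom} follows from \eqref{eq:degree} and the divisor equation. This proves the first statement.

The components along $1$ and $1_j$ of a quantum product with an element of $H$ are invariants with a distant insertion. So they vanish, which proves the second statement.

For the third one, let $Z$ be the span of $\pt$ and the $\pt_j$. Let $\overline S$ be the operator of genus zero two-point descendent invariants of $\overline\X$, again summed over the contracted classes. Both $\overline S$ and $\rho\,*$ preserve $Z$ and $H\oplus Z$, and the cup product with $\rho$ maps $H\oplus Z$ into $Z$. Hence the quantum differential equation and \eqref{eq:degree} show that the operator induced by $\overline S$ on $(H\oplus Z)/Z=H$ satisfies \eqref{eq:S}. Moreover $Z$ is orthogonal to $H\oplus Z$. Finally, a class with $n\geq2$ insertions from $H\oplus Z$ vanishes as soon as one of them lies in $Z$. Therefore the descendent-ancestor formula for $\overline\X$, restricted to $H[z]$, reduces to \eqref{eq:G} modulo affine functions.
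\end{proof}

\subsection{Comparison with simple singularities}
Put $\omega=\frac{dx_1\wedge dx_2}{x_1x_2}$. The Gauss-Manin system $\mathrm{GM}$ of $\X$ is the top cohomology of a logarithmic de Rham complex with differential $zd+df_q\wedge$. When all $q_i\neq0$, this is the complex of polynomial forms on $\C^2$ with logarithmic poles along the coordinate axes, tensored with $\C[z]$. We use the following nonequivariant case of the mirror theorem of Coates, Corti, Iritani and Tseng.

\begin{thm}[\cite{CCIT}, Theorem 1.1 and Section 4]
\label{thm:ccit}
There is a graded isomorphism $\Theta$ from $\mathrm{GM}$ onto $H^*_\CR(\X)[z,q]$, linear over $\C[z,q]$, that intertwines the Gauss-Manin connection with the pull-back of the quantum connection by the mirror map. For $b\in B$ we have $\Theta(\mathbf{x}^b\omega)\equiv\varphi_b$ modulo $q$.
\end{thm}

No completion is needed here, since $z$ and the $q_i$ have positive degrees.

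In our case the mirror map is trivial. Indeed, by \eqref{eq:int} every effective class $\beta\neq0$ has $D_i\cdot\beta<0$ for some compact divisor $D_i$. If this number is an integer, the $q^\beta$-term of the $I$-function is divisible by $D_i$. If it is not, this term lies in a twisted sector supported at a point. In both cases it takes values in $H$. The $I$-function is homogeneous of degree zero, while $q^\beta$ and the elements of $H$ have degrees greater than $\frac12$. So the $I$-function is $1+O(z^{-2})$.

\begin{prop}
\label{prop:mirror}
Under the isomorphism of Lemma~\ref{lem:iso}, the operator $U=c_1(\X)\,*$ on $H$ equals $U_{v(q)}$, where $v(q)$ is the point of the Frobenius manifold given by $f_q$. For generic $q$ its eigenvalues are distinct and nonzero.
\end{prop}

\begin{proof}
We first consider the eigenvalues of $U_{v(q)}$. By the Euler identity, the value of $f_q$ at a critical point is $\sum_i(1-\wt(x_i))q_ix_i$.

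In the chain case, for $q_1\neq0$, the coordinates $x_1$ of the critical points are the roots of a nonzero constant of order $(k-1)s+1=\dim A$. So the critical values are distinct and nonzero.

In the loop case take first $q_1=0$ and $q_2\neq0$. There are $k$ critical points with $(2k-1)x_1^k=q_2$ and $x_2=-kx_1^{k-1}$, and their critical values are distinct and nonzero. The other $k$ critical points have $x_1^k=-q_2$ and $x_2=0$. For small $q_1\neq0$ their critical values become $q_1x_1+O(q_1^2)$. So all $2k$ values are distinct and nonzero.

Now consider the Brieskorn lattice
\[
\Omega^2_{\C^2}[z,q]\big/(zd+df_q\wedge)\Omega^1_{\C^2}[z,q].
\]
It is a free $\C[z,q]$-module with basis $\mathbf{x}^b\omega$, $b\in B$. By the construction of the Frobenius manifold \cite{Her,Sai}, it has a homogeneous frame indexed by $A$ which agrees with this basis at $q=0$, and in which the connection along $z\partial_z$ is $z\partial_z-z^{-1}U_{v(q)}+\mu$.

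The inclusion of holomorphic forms into logarithmic forms gives a morphism of connections from the Brieskorn lattice to $\mathrm{GM}$. Composing it with $\Theta$, we obtain a linear map $M(q,z)\colon A\to H^*_\CR(\X)$. It is polynomial in $q$ and $z$ and homogeneous, and $M(0,z)$ is the isomorphism of Lemma~\ref{lem:iso}. It satisfies
\begin{equation}
z\partial_zM+\mu M-M\mu=z^{-1}\bigl(UM-MU_{v(q)}\bigr),
\label{eq:intertwine}
\end{equation}
where $U=c_1(\X)\,*$ and $\mu=|\cdot|-1$ act on all of $H^*_\CR(\X)$.

Since $H$ is an ideal containing $c_1(\X)$, the operator $U$ acts by zero on $H^*_\CR(\X)/H$. Project \eqref{eq:intertwine} to this quotient. The lowest coefficient in $z$ of the projection of $M$ then vanishes on the image of $U_{v(q)}$, and this operator is invertible for generic $q$. So the projection is zero, and $M$ takes values in $H$.

Let $M_jz^j$ be the highest term of $M$. By \eqref{eq:intertwine} we have $jM_j+[\mu,M_j]=0$. The eigenvalues of $\mu$ on $A$ and on $H$ lie in $(-\frac12,\frac12)$, so $j=0$. Now \eqref{eq:intertwine} says that $\mu M=M\mu$ and $UM=MU_{v(q)}$. As $M$ is homogeneous and $\deg q_i>0$, the first equality shows that $M$ does not depend on $q$. Hence $M$ is the isomorphism of Lemma~\ref{lem:iso}.
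\end{proof}

\begin{thm}
\label{thm:ambient}
Suppose that $f_0$ has type $D_N$ with $N\geq4$, or type $E_7$, and let $\g$ be the corresponding untwisted affine Lie algebra. Then $\F^q_\X$ solves the hierarchy of $\g$ for every $q$.
\end{thm}

\begin{proof}
Let $q$ be generic. By Proposition~\ref{prop:mirror}, multiplication by $\rho$ on $H$ has distinct nonzero eigenvalues, so $C^q$ is semisimple. By Proposition~\ref{prop:narrow} and Theorem~\ref{thm:teleman}, we have $C^q=R.K^y$ for $n\geq1$, where $R$ satisfies \eqref{eq:R} with $U=U_{v(q)}$. By Proposition~\ref{prop:criterion} the series $\G^{C^q}$ solves the hierarchy, and hence so does $\F^q_\X$. The coefficients of $\F^q_\X$ are polynomials in $q$, so the equations hold for all $q$.
\end{proof}

For $D_4^{(3)}$ we need the analogous statement in type $E_6$. Denote Witten's $3$-spin CohFT by $\mathrm{W}$. Its Frobenius manifold is that of $x_3^3$ \cite{PPZ}.

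\begin{lem}
\label{lem:e6}
Let $\X$ be the chain surface with $k=s=2$. Then $\F^{C^0\otimes\mathrm{W}}$ solves the hierarchy of $E_6^{(1)}$. Here the phase space is identified with the Milnor ring of $x_1^2x_2+x_2^2+x_3^3$ by Lemma~\ref{lem:iso}.
\end{lem}

\begin{proof}
Let $\mathrm{W}^u$ be the shift of $\mathrm{W}$ to the point $x_3^3+ux_3$. For generic $q$ and $u$, both $C^q$ and $\mathrm{W}^u$ are semisimple. Denote their operators by $(\mu',U',R')$ and $(\mu'',U'',R'')$, and put
\[
\mu=\mu'\otimes1+1\otimes\mu'',\qquad U=U'\otimes1+1\otimes U''.
\]
The $R$-matrix of $C^q\otimes\mathrm{W}^u$ is $R'\otimes R''$, and it satisfies \eqref{eq:R} for these operators. The idempotents of this CohFT are eigenvectors of $U$, and the eigenvalues of $U$ are generically distinct.

The Brieskorn lattice of $f_q+x_3^3+ux_3$ is the tensor product of the Brieskorn lattices of the two summands. Compare the tensor product of their flat frames with the flat frame of the $E_6$ singularity. The transition matrix satisfies \eqref{eq:intertwine}, so it is the identity by the last paragraph of the proof of Proposition~\ref{prop:mirror}. Thus $U$ is the multiplication by the Euler vector field at the corresponding point of the Frobenius manifold of $E_6$.

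By Proposition~\ref{prop:criterion}, the series $\G^{C^q\otimes\mathrm{W}^u}$ solves the hierarchy. Its coefficients are polynomials in $q$ and $u$. At $q=u=0$ we have $U=0$ and $S=1$, and the series becomes $\F^{C^0\otimes\mathrm{W}}$.
\end{proof}

\subsection{Reduction to the twisted hierarchies}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We choose the surface $\X$ and specialize $q$ as follows. The last column is the image of $A'$ under the isomorphism of Lemma~\ref{lem:iso}.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{llll}
\hline
$\bar\g$ & $\X$ & $q$ & Basis of $A'$\\
\hline
$A_{2n}^{(2)}$ & loop, $k=n+1$ & $q_1=q_2=0$ & $D_1,\ D_2$\\
$A_{2n-1}^{(2)}$ & loop, $k=n$ & $q_1=0$ & $nD_1+D_2$\\
$D_{n+1}^{(2)}$ & chain, $(k,s)=(2,n+1)$ & $q_1=0$ & $D_1$\\
$E_6^{(2)}$ & chain, $(k,s)=(3,3)$ & $q_1=0$ & $D_1$\\
$D_4^{(3)}$ & chain, $(k,s)=(2,2)$ & $q_1=0$ & $D_1\otimes1,\ D_1\otimes x_3$\\
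\hline
\end{tabular}
\end{center}
Let $\widetilde\F$ be $\F^q_\X$ in the first four rows and $\F^{C^0\otimes\mathrm{W}}$ in the last one. By Theorem~\ref{thm:ambient} and Lemma~\ref{lem:e6}, it solves the hierarchy of the algebra $\g$ of Table~\ref{tab:fold}.

Let $\xi$ be one of the divisors in the last column. We claim that every invariant with an insertion of $\xi$ and at least one further narrow insertion vanishes, for arbitrary powers of the $\psi$-classes.

Nonconstant maps contribute only in the second row. There they have their image in $D_2$, and $\xi$ restricts to zero on $D_2$ by \eqref{eq:int}.

For constant maps, all the evaluation maps to the coarse space coincide. If the further insertion is a twisted sector, then the image is the orbifold point, and $\xi$ pulls back to zero. If it is a divisor, then its product with $\xi$ is a multiple of the class of a generic point. Over such a point the virtual class is $\lambda_g^2=0$ when $g\geq1$. When $g=0$, stability provides a third insertion, and it vanishes at a generic point. These arguments apply to the classes on $\Mb_{g,n}$, so they also cover the last row. The claim is proved.

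The orthogonal complement of $A'$ is spanned by the twisted sectors, together with $D_2$ in the second row. In the last row these sectors are tensored with the phase space of $\mathrm{W}$. The invariants with such insertions are computed on an open substack of $\X$. In the second row this is $\X\setminus D_0$. It is the total space of $\mathcal{O}(-n)\to\mathbb{P}(1,2n-1)$, because $b_1-nb_2+(2n-1)b_3=0$. In the other rows it is the chart of the cone spanned by $b_1$ and $b_2$. These are the targets of Table~\ref{tab:main}.

By Lemma~\ref{lem:position} we have $A'=V'$, and its orthogonal complement is $\bar V$. Hence
\[
\widetilde\F=\F+(\text{a linear function of the extra times}).
\]
So $\F$ solves the hierarchy of $\g$ and does not depend on the extra times. By \eqref{eq:degree} and its analogue for $C^0\otimes\mathrm{W}$, only finitely many genera contribute to each monomial in the times. We may therefore give $\varepsilon$ any nonzero value and apply Theorem~\ref{thm:char} to $\exp(\varepsilon^{-2}\F)$. The theorem is proved.
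\end{proof}

\begin{cor}
\label{cor:initial}
For each row of Table~\ref{tab:main}, all the descendent invariants with at least two insertions are determined by the twisted hierarchy and by the genus zero invariants $\langle\tau_0(\phi_1)^{j+1}\tau_0(\phi_m)\rangle_0$, where $m\in I$ and $j\geq0$. Only finitely many of the latter are nonzero.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:char}, it suffices to know the invariants $\langle\tau_0(\phi_1)^{j+1}\tau_0(\phi_m)\rangle_g$ with $m\in I$. In the first four rows, the contribution of a curve class $\beta$ vanishes by \eqref{eq:degree} unless
\begin{equation}
m+1=j\Bigl(\frac h2-1\Bigr)+hg+h\,c_1(\X)\cdot\beta.
\label{eq:selection}
\end{equation}
Since $m+1<h$ for $m\in I$, this forces $g=0$ and bounds $j$. In the last row the charge is $\frac73$, and the condition reads $m+1=3j+8g$ with $m\in\{1,5\}$. The conclusion is the same.
\end{proof}

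\section{Examples}
\label{sec:examples}
We write $x=t^{1,0}$ and omit $\tau_0$ from the correlators.

\subsection{The Sawada-Kotera hierarchy and $[\C^2/\mu_3]$}
For $[\C^2/\mu_3](1,1)$, the classes $\phi_1$ and $\phi_5$ are the twisted sectors of ages $\frac23$ and $\frac43$. We have $\eta(\phi_1,\phi_5)=\frac13$ and $\langle\phi_1^3\rangle_0=\frac13$. By \eqref{eq:selection}, the function $w=\partial_x^2\F$ has the initial value $w=\frac x3$.

To normalize the flow $t^{5,0}$ we need one more invariant. For the insertions $\phi_1^4\phi_5$, the two bundles in \eqref{eq:hh} coincide and have rank one. By Grothendieck-Riemann-Roch (see \cite{Fed}), their first Chern class on $\Mb_{0,5}$ is $-\frac19(\psi-\Delta)$. Here $\psi=\psi_1+\cdots+\psi_5$, and $\Delta$ is the sum of the six boundary divisors on which two of the first four points come together. Since $\psi^2=45$, $\psi\cdot\Delta=18$ and $\Delta^2=0$, we obtain
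\[
\langle\phi_1^4\phi_5\rangle_0=\frac13\cdot\frac{45-36}{81}=\frac1{27}.
\]

The first equation of the hierarchy of type $A_2^{(2)}$ has the Hirota form $(D_1^6+9D_1D_5)\tau\cdot\tau=0$ \cite{DJKM}. With the above normalization, Theorem~\ref{thm:main} gives
\begin{equation}
\frac{\partial^2\F}{\partial x\,\partial t^{5,0}}=\frac{w^3}{6}+\frac{\varepsilon^2}{12}ww_{xx}+\frac{\varepsilon^4}{360}w_{xxxx}.
\label{eq:sk}
\end{equation}
The $x$-derivative of \eqref{eq:sk} is the Sawada-Kotera equation. Solving it with the initial value $\frac x3$, we find for instance
\[
\langle\phi_1^5\phi_5^2\rangle_0=\frac2{81},\qquad\langle\phi_1\phi_5\rangle_1=0,\qquad\langle\phi_1^2\phi_5^2\rangle_1=\frac1{972},\qquad\langle\phi_1\phi_5^4\rangle_2=\frac{13}{104976}.
\]

The next flow provides a consistency check. Normalizing the seventh order Sawada-Kotera equation \cite{Ito} by the genus zero topological recursion relation, we get
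\[
\frac{\partial^2\F}{\partial x\,\partial t^{1,1}}=\frac{w^4}2+\varepsilon^2\Bigl(\frac14ww_x^2+\frac12w^2w_{xx}\Bigr)+O(\varepsilon^4).
\]
This predicts $\langle\tau_1(\phi_1)\phi_1^2\rangle_1=\frac1{108}$. The genus one topological recursion relation gives the same value:
\[
\langle\tau_1(\phi_1)\phi_1^2\rangle_1=2\langle\phi_1\phi_5\rangle_1+\frac14\langle\phi_1^4\phi_5\rangle_0=\frac1{108}.
\]

\subsection{The initial values in types $A_{2n}^{(2)}$ and $E_6^{(2)}$}
In these two cases \eqref{eq:selection} has the single solution $j=1$, $m=\frac h2-2$. The corresponding three-point invariant has no obstruction bundle, so it equals $\frac1r$. Let $m\in I$, and set all the times other than $x$ to zero. Then
\[
\frac{\partial^2\F}{\partial x\,\partial t^{m,0}}=\delta_{m,2n-1}\,\frac x{2n+1}\quad\text{for }[\C^2/\mu_{2n+1}](1,n),\qquad
\frac{\partial^2\F}{\partial x\,\partial t^{m,0}}=\delta_{m,7}\,\frac x9\quad\text{for }[\C^2/\mu_9](3,2).
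\]
As for the Witten-Kontsevich tau function, one normal coordinate starts as a multiple of $x$ and the others start at zero. By Corollary~\ref{cor:initial}, these initial values determine all the descendent integrals of the classes \eqref{eq:hh} with at least two marked points.

\end{document}
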